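\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{The spectral type of Schr\"odinger operators\\ generated by primitive morphisms is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Discrete Schr\"odinger operators whose potential is generated by a primitive morphism are considered. Hof, Knill and Simon (1995) proved that their spectrum is generically purely singular continuous when the language is palindromic, and introduced class~$\cP$ to produce such languages. We show that no decidable condition on the morphism and the coupling characterizes their conclusion. From any counter machine we compute a primitive morphism with the following property at all large couplings. If the machine runs forever, every operator of the subshift has pure point spectrum. If it halts, the spectrum is purely singular continuous, both almost surely and generically. The main tool is a renormalization of the eigenvalue equation in which the asymmetry of a solution obeys a programmable piecewise linear recurrence.
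\end{abstract}

\section{Introduction}

A bi-infinite word $\omega$ over a finite set of numbers can be read as a one-dimensional medium. An electron in this medium is described by the operator
\[
(H_\omega\psi)(x)=\psi(x-1)+\psi(x+1)+\lambda\,\omega_x\psi(x)
\]
on $\ell^2(\Z)$, where $\lambda>0$ is the \emph{coupling}. In the standard models of quasicrystals, $\omega$ ranges over the subshift $X_\sigma$ of a primitive morphism $\sigma$, such as the Fibonacci morphism $0\mapsto01$, $1\mapsto0$. The basic problem is to read the spectral type of $H_\omega$ from the rules of $\sigma$. For aperiodic $X_\sigma$ there is no absolutely continuous spectrum, so one has to separate eigenvalues from singular continuous spectrum.

Hof, Knill and Simon \cite{HKS} found a combinatorial criterion. If the language contains infinitely many palindromes, then the spectrum is purely singular continuous for generic $\omega$. This applies to their class~$\cP$, formed by the morphisms $a\mapsto pq_a$ with $p$ and all $q_a$ palindromes. How much of the palindromic case is covered by class~$\cP$ was studied by Tan \cite{Tan} on two letters, by Labb\'e \cite{Labbe}, by Harju, Vesti and Zamboni \cite{HVZ}, and by Labb\'e and Pelantov\'a \cite{LP} for marked morphisms.

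A second criterion uses repetitions. Damanik \cite{Dam00} proved that a factor of exponent greater than $3$ excludes eigenvalues for almost every $\omega$. For Sturmian words they are excluded for every $\omega$ \cite{DKL}. In the other direction, numerical work suggests localized states for the Rudin--Shapiro word \cite{DJR}. The surveys \cite[Section 9.4]{DamGordon} and \cite{DamSurvey} ask whether singular continuous spectrum holds throughout the class of primitive morphisms, and the first also asks for new ways to prove the absence or presence of eigenvalues.

One may hope that a longer list of such criteria will eventually classify all primitive morphisms. We show that this is impossible. Both spectral types occur, and no algorithm tells them apart.

\begin{theorem}\label{thm:main}
From a counter machine $\M$ one can compute a finite set $\A$ of positive integers, a primitive morphism $\sigma:\A^*\to\A^*$ with an aperiodic fixed point, and an integer $\lambda_0$, such that the following holds for every $\lambda\geq\lambda_0$.
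\begin{enumerate}[\rm(i)]
\item If $\M$ does not halt, then $H_\omega$ has pure point spectrum for every $\omega\in X_\sigma$. Each eigenfunction has a center $s$ with $|\psi(x)|\leq|\psi(s)|\,(1+|x-s|)^{-2}$ for all $x$.
\item If $\M$ halts, then $H_\omega$ has purely singular continuous spectrum for all $\omega$ in a dense $G_\delta$ subset of $X_\sigma$ of full measure.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Given a primitive morphism over a set of integers and an integer coupling, each of the following properties is undecidable: pure point spectrum for every $\omega$; pure point spectrum for almost every $\omega$; purely singular continuous spectrum for almost every $\omega$; purely singular continuous spectrum for generic $\omega$.
\end{corollary}

The last property is the conclusion of the theorem of Hof, Knill and Simon. Our words contain no palindrome of length greater than one, so part (ii) rests on a different mechanism.

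The closest results known to us are of two kinds. Colbrook \cite{Col} and Colbrook and Coote \cite{CC} proved lower bounds for computing spectral types of general Schr\"odinger operators, whose potential is an infinite amount of data. The spectral gap is undecidable for many-body spin systems \cite{CPW,BCLP}. In Theorem~\ref{thm:main} there is a single particle, and the input is a finite list of words which generates a self-similar potential.

Here is the idea. At large coupling, a solution has one dominant peak in a block of level $n$. Let $\Delta_n$ be the difference between its logarithmic decays towards the two ends of the block. If two copies of the block are adjacent, the peak spreads over both when $\Delta_n$ is bounded, and stays in one when $|\Delta_n|$ is large. Other copies of the block damp the solution by $e^{-|\Delta_n|}$. Therefore $\Delta_{n+1}$ is a linear function of $\Delta_n$ and of $|\Delta_n|,|\Delta_{n-1}|,\dots$, with coefficients chosen by the morphism. Such a recurrence can simulate a machine.

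Simulation by piecewise linear maps is classical \cite{KCG,SS}. So is the elimination of nonresonant sites scale by scale \cite{FS}, which Niu and Nori \cite{NN} applied to the Fibonacci chain. We prove the versions that we need.

Section~\ref{sec:prelim} fixes the notation. The recurrence is constructed in Section~\ref{sec:rec} and the morphism in Section~\ref{sec:morph}. Section~\ref{sec:sol} describes solutions at all scales. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:proof}, and Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Morphisms and operators}

A morphism $\sigma:\A^*\to\A^*$ is \emph{primitive} if for some $k$ every letter occurs in every $\sigma^k(a)$. Its subshift $X_\sigma$ consists of the bi-infinite words all of whose factors occur in the words $\sigma^n(a)$. It is minimal and uniquely ergodic \cite{Que}, and ``almost every'' refers to its invariant measure. We use the following known facts.

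\begin{theorem}\label{thm:known}
Let $\sigma$ be primitive with an aperiodic fixed point.
\begin{enumerate}[\rm(i)]
\item {\rm\cite{HKS,Simon}} No $H_\omega$, $\omega\in X_\sigma$, has absolutely continuous spectrum. The set of $\omega$ for which $H_\omega$ has no eigenvalue is a $G_\delta$.
\item {\rm(Schnol's theorem, see \cite{DF})} The spectral measures of $H_\omega$ are carried by the energies at which the eigenvalue equation has a nonzero solution with $\psi(x)=O(1+|x|)$.
\end{enumerate}
\end{theorem}

Put $\mu=1/\lambda$, write the energy as $\lambda E$, and replace $\psi(x)$ by $(-1)^x\psi(x)$. The eigenvalue equation becomes
\begin{equation}\label{eq:main}
(\omega_x-E)\,\psi(x)=\mu\,\psi(x-1)+\mu\,\psi(x+1).
\end{equation}
We only consider real solutions and $|E|\leq\max\A+2$.

\subsection{Elimination of a factor}

\begin{definition}
Fix $E$, and let the word $w$ occupy the sites strictly between $x$ and $x'$. We say that $w$ has \emph{data} $(t,l,r)$, where $t\neq0$, if every solution of \eqref{eq:main} on these sites satisfies
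\[
\mu\,\psi(x+1)=l\,\psi(x)+t\,\psi(x'),\qquad \mu\,\psi(x'-1)=t\,\psi(x)+r\,\psi(x').
\]
The \emph{weight} of $w$ is $W(w)=-\log|t|$.
\end{definition}

Data are unique when they exist. The empty word has data $(\mu,0,0)$. Let $w=w_0m_1w_1\cdots m_kw_k$ lie between $x_0$ and $x_{k+1}$, where $m_i$ is a letter at the site $x_i$ and $w_i$ has data $(t_i,l_i,r_i)$. Then \eqref{eq:main} gives
\begin{equation}\label{eq:three}
a_i\,\psi(x_i)=t_{i-1}\psi(x_{i-1})+t_i\,\psi(x_{i+1}),\qquad a_i=m_i-E-r_{i-1}-l_i .
\end{equation}
We call $a_i$ the \emph{coefficient} of the site $x_i$.

\begin{lemma}\label{lem:chain}
Let $\eta\leq1/2$. If $|a_i|\geq\eta$ and $|t_i|\leq\eta^{10}$ for all $i$, then $w$ has data $(t,l,r)$, and
\begin{gather*}
W(w)=\sum_i W(w_i)+\sum_i\log|a_i|+O(k\eta),\\
l=l_0+t_0^2\bigl(a_1^{-1}+O(\eta)\bigr),\qquad r=r_k+t_k^2\bigl(a_k^{-1}+O(\eta)\bigr).
\end{gather*}
\end{lemma}

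\begin{proof}
For $k=1$, equation \eqref{eq:three} gives $t=t_0t_1/a_1$, $l=l_0+t_0^2/a_1$ and $r=r_1+t_1^2/a_1$. In general, merge the words one at a time from the left. By induction, the merged word has $|t|\leq\eta^{10}$ and the next coefficient is changed by at most $2\eta^{19}$. This gives $W(w)$ and $r$. Merging from the right gives $l$.
\end{proof}

The next lemma treats a word with one resonant part.

\begin{lemma}\label{lem:core}
Let $w=LZR$ lie between $x$ and $x'$, where $Z$ is nonempty and $L$, $R$ have data $(t_L,l_L,r_L)$, $(t_R,l_R,r_R)$. For a solution $\psi$, put $\psi_-=\psi(x)$ and $\psi_+=\psi(x')$, and let $\zeta_-$, $\zeta_+$ be its values at the first and last site of $Z$. Then
\begin{equation}\label{eq:flux}
\mu\,\psi(x+1)=l_L\psi_-+t_L\zeta_-,\qquad \mu\,\psi(x'-1)=r_R\psi_++t_R\zeta_+ ,
\end{equation}
and there is a matrix $A$ of determinant $-1$, independent of $\psi$, such that
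\begin{equation}\label{eq:A}
\begin{pmatrix}\zeta_-\\ t_L\psi_-\end{pmatrix}=A\begin{pmatrix}\zeta_+\\ t_R\psi_+\end{pmatrix}.
\end{equation}
If $A_{21}\neq0$, then $w$ has data
\[
t=t_Lt_R/A_{21},\qquad l=l_L+A_{11}t_L^2/A_{21},\qquad r=r_R-A_{22}t_R^2/A_{21}.
\]
If $Z$ is a letter with coefficient $a$, then $A=\bigl(\begin{smallmatrix}1&0\\ a&-1\end{smallmatrix}\bigr)$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:flux} is the definition of data. Each vector in \eqref{eq:A} determines the solution, so $A$ exists. For two solutions, the determinants of the left vectors and of the right vectors equal $\mu$ times the Wronskian, with opposite signs. Hence $\det A=-1$. To get the data, solve \eqref{eq:A} for $\zeta_\pm$ and substitute in \eqref{eq:flux}. The last claim is \eqref{eq:three}.
\end{proof}

\subsection{Counter machines}

A \emph{counter machine} has finitely many states and two counters with nonnegative integer values. In one step it reads which counters are zero, changes its state, and changes each counter by at most one. It is undecidable whether a machine started with empty counters reaches its halting state \cite{Minsky}. We assume, as we may, that the machine begins by emptying both counters and never leaves the halting state.

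\section{A recurrence which simulates a machine}\label{sec:rec}

We will control neither the moment at which the recurrence starts nor its initial sign, and it will be subject to errors. The simulation has to tolerate all three. Put
\[
\nu(x)=|x+\tfrac12|-\tfrac12,\qquad \chi(x)=\nu(2x-1)-\nu(2x-2)+1 .
\]
The function $\nu$ maps integers to nonnegative integers, fixes every $x\geq0$, and has $\nu(-1)=0$. The function $\chi$ equals $0$ for $x\leq1/4$ and $2$ for $x\geq3/4$.

\begin{definition}
A \emph{program} is a sequence, of some period $G$, of affine forms with integer coefficients
\[
n_g=\kappa_{g,0}+\sum_{j\geq1}\kappa_{g,j}\,\xi_{g-j}\qquad(\text{finite sums}),
\]
called \emph{gates}. The gates $rG,\dots,rG+G-1$ form \emph{round} $r$. An \emph{execution} starting at a gate $g_0$ of round $0$ is a sequence of nonnegative integers with $\xi_g=0$ for $g<g_0$ and $\xi_g=\nu(n_g)$ for $g\geq g_0$, except that $\xi_{g_0}$ and $\xi_{g_0+1}$ may instead be arbitrary even numbers.
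\end{definition}

\begin{lemma}\label{lem:program}
From $\M$ one can compute a program and constants $C$, $\epsilon>0$ such that every execution has the following properties.
\begin{enumerate}[\rm(i)]
\item If $\M$ does not halt, the last gate of a round never has value $1$. If $\M$ halts, it has value $1$ in all late rounds.
\item Let a real sequence $\tilde\xi$ be obtained by adding errors $\epsilon_g$ to $\xi_{g_0}$, $\xi_{g_0+1}$ and to every later evaluation of a gate. If $\sum|\epsilon_g|\leq\epsilon$, then $|\tilde\xi_g-\xi_g|\leq C\sum|\epsilon_{g'}|$ for all $g$. For the last gate of a round $r\geq4$, the sum may be restricted to the rounds $r-2$ and $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent truth values by $0$ and $2$. The function $\chi$ is computed by three gates, and $\chi(4-x-y)$ is the negation of ``$x$ and $y$''. So every Boolean function can be computed by copies of $\chi$. A round consists of four parts.
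\begin{enumerate}[1.]
\item A gate \textsc{one}, with the constant form $1$.
\item A Boolean circuit. Its inputs, each first passed through $\chi$, are the gate \textsc{one} of round $r-2$ and the state bits and counters of round $r-1$. If the first input is false, the circuit outputs the initial state and no counter instruction. Otherwise it outputs the next state of $\M$ and the counter instructions. It also outputs a bit \textsc{run}, which is false exactly when the new state is the halting state.
\item Two counter gates, with the form ``old value $+$ increment bit $-$ decrement bit''. A value $v$ represents the content $\lceil v/2\rceil$.
\item A last gate, whose form is $2\cdot\textsc{run}$ plus the gate \textsc{one} of round $r-2$.
\end{enumerate}
In rounds $r\leq1$ the last gate is even. All gates of round $1$, except possibly the first, are evaluated correctly, so this round produces the initial state. Each later round either restarts $\M$ or performs one step, and there is no restart after round $3$. As $\M$ first empties its counters, (i) follows.

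In rounds $0$ and $1$, the bound in (ii) holds because $\nu$ is Lipschitz. Later we argue by induction. As long as the arguments of $\chi$ are within $1/4$ of their integer values, the error in the output of a copy of $\chi$ is at most the sum of the $|\epsilon_g|$ of its own three gates. Since $\nu$ is $1$-Lipschitz, the error of a counter grows in a round by at most the sum of the $|\epsilon_g|$ of that round. Every other gate is a fixed Lipschitz function of these values and of the gates \textsc{one}. For small $\epsilon$ the induction continues, and (ii) follows.
\end{proof}

Consider integers $\alpha_{i,j}$ and $\beta_j$, where $i\in\Z/P\Z$ and $0\leq j\leq J$, and a number $\delta>0$. A \emph{trajectory} with initial phase $i$ is a real sequence $y_0,\dots,y_k$ with $y_0=\pm1$, extended by $y_\ell=0$ for $\ell<0$, such that
\begin{equation}\label{eq:rec}
y_{\ell+1}=y_\ell+\sum_{j=0}^J\alpha_{i+\ell,j}\,|y_{\ell-j}|+e_\ell,\qquad |e_\ell|\leq\delta(\ell+1)^2\qquad(0\leq\ell<k).
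\end{equation}
If $i+k\equiv0\pmod P$, its \emph{output} is $z=y_k+\sum_j\beta_j|y_{k-j}|$.

\begin{proposition}\label{prop:rec}
From $\M$ one can compute $P$, $J$, $\alpha_{i,j}$, $\beta_j$ and a rational $\delta\in(0,1/200]$ such that:
\begin{enumerate}[\rm(a)]
\item every trajectory satisfies $|y_k|\geq2^k/20$;
\item if $\M$ does not halt, every output satisfies $|z|\geq2^k/20$;
\item if $\M$ halts, there are a multiple $k>J$ of $P$ and a constant $C$ such that every trajectory $y_0,\dots,y_k$ with initial phase $0$ and $y_0=1$ has $|z|\leq C\max_{J\leq\ell<k}|e_\ell|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the program of Lemma~\ref{lem:program} and $P=2G$. Let $0\leq i<P$, and write $Y_g$ and $Y'_g$ for the terms $y_\ell$ with $i+\ell=2g$ and $i+\ell=2g+1$. Put
\[
D_g=|Y'_g|-|Y_g|,\qquad F_g=2\kappa_{g,0}|Y_g|+\sum_{j\geq1}4^j\kappa_{g,j}D_{g-j}.
\]
The recurrence and the output are defined by
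\[
Y'_g=Y_g+F_g,\qquad Y_{g+1}=Y'_g-F_g+3|Y_g|,\qquad z=Y_g-2D_{g-1}.
\]
They have the required form.

Suppose first that all $e_\ell$ vanish, and let $g_0=\lfloor i/2\rfloor$. Then $Y_g=4^gB$ for some $B>0$ and all $g\geq g_0+2$. Put $\xi_g=D_g/(2\cdot4^gB)$. Whenever $Y_g=4^gB$, we have
\begin{equation}\label{eq:gate}
Y'_g=Y_g(1+2n_g),\qquad \xi_g=\nu(n_g),\qquad Y_g-2D_{g-1}=Y_g(1-\xi_{g-1}).
\end{equation}
There are four possible starts.
\begin{itemize}
\item If $Y_{g_0}=1$, then \eqref{eq:gate} holds for all $g\geq g_0$.
\item If $Y_{g_0}=-1$, then $Y'_{g_0}$ is odd, $Y_{g_0+1}=2$, and $\xi_{g_0}=D_{g_0}$ is even.
\item If $Y'_{g_0}=1$, then $Y_{g_0+1}=1$ and $\xi_{g_0}=2$.
\item If $Y'_{g_0}=-1$, then $Y_{g_0+1}=-1$, $Y'_{g_0+1}$ is odd and $Y_{g_0+2}=2$. Here $\xi_{g_0}=4$, and $\xi_{g_0+1}=D_{g_0+1}$ is even.
\end{itemize}
So $\xi$ is always an execution. As $1+2n_g$ is odd, we get $|y_k|\geq2^k/8$. If $\M$ does not halt, then $|z|\geq|y_k|$. This follows from \eqref{eq:gate} and Lemma~\ref{lem:program}(i), or from $D_{g-1}\geq0$ when $Y_g=-1$.

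Now allow errors, and continue the trajectory with $e_\ell=0$ for $\ell\geq k$. The term $F_g$ still cancels in $Y_{g+1}$. For small $\delta$, the limit $\tilde B=\lim4^{-g}Y_g$ therefore exists and equals $B+O(\delta)$. Moreover, for $g\geq g_0+2$,
\[
4^{-g}Y_g-\tilde B=O(\epsilon'_g),\qquad\text{where}\quad \epsilon'_g=\sum_{\ell\geq2g-i}2^{-\ell}|e_\ell| .
\]
Hence $\tilde\xi_g=D_g/(2\cdot4^g\tilde B)$ is a perturbation of $\xi$ as in Lemma~\ref{lem:program}(ii). Its errors are $O(\delta)$ at the first two gates and $O(\epsilon'_g)$ afterwards, so their sum is $O(\delta)$. It follows that $y_k$ and $z$ change by a factor $1+O(\delta)$ in (a) and (b), which proves both for small computable $\delta$. For (c), let $k$ be a large multiple of $P$, so that $\xi_{g-1}=1$ for $g=k/2$. By the last claim of Lemma~\ref{lem:program}(ii), $z$ is bounded in terms of the $\epsilon'$ of gate $g$ and of the three preceding rounds. These involve only $e_\ell$ with $J\leq\ell<k$.
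\end{proof}

\section{Construction of the morphism}\label{sec:morph}

Let $\alpha^*$ be the largest of the sums $\sum_j|\alpha_{i,j}|$ and $\sum_j|\beta_j|$. Fix
\[
C_1=4(J+1)(\alpha^*+1),\qquad\text{an even integer } K\geq\max(10^5,\,10C_1/\delta),\qquad \Lambda=100K^2 .
\]

\subsection{Blocks and markers}

We first define an auxiliary morphism $\varphi$ on \emph{block letters} and \emph{markers}. It fixes the markers. The block letters are
\[
u,\quad f,\quad c,\quad p_i,\quad q_{i,j},\quad o_j\qquad(i\in\Z/P\Z,\ 1\leq j\leq J).
\]
We put $q_{i,0}=p_i$ and let $o_0$ be the empty word. The symbols $d,d'$ always denote block letters other than $u$. The letters $p_i$ will run the recurrence, the letters $q_{i,j}$ and $o_j$ will store its past values, and $c$ will read its output.

A \emph{cell} is a word $[d]=m\,d\,m'$ or $[d\,d']=m\,d\,m'\,d'\,m''$. Each cell that we write has its own new markers, which are used nowhere else. A \emph{hole} is a cell or a single marker. Every $\varphi(b)$ has the form $u\,v_1\,u\,v_2\cdots v_k\,u$, where the $v_i$ are holes and $v_1$, $v_k$ are cells $[f]$. The holes are as follows.
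\begin{itemize}
\item $\varphi(f)$ has $K$ cells $[f]$.
\item $\varphi(q_{i,j})$ and $\varphi(o_j)$ have $K$ cells. The second one is $[f\,q_{i,j-1}]$, respectively $[f\,o_{j-1}]$, and the others are $[f]$.
\item $\varphi(p_{i+1})$ has a \emph{central cell} $[p_i]$, with $K/2$ cells on each side. For each $j$ there are $|\alpha_{i,j}|$ cells $[f\,q_{i-j,j}]$ on one side and as many cells $[f\,o_j]$ on the other. The former are on the left exactly when $\alpha_{i,j}>0$. The remaining cells are $[f]$.
\item $\varphi(c)$ is built like $\varphi(p_1)$, with $\beta_j$ in place of $\alpha_{0,j}$.
\item $\varphi(u)$ has two halves, each with its own set of $\Lambda$ \emph{repeated markers}. From the end of the word towards the middle, a half consists of:
\begin{itemize}
\item $K$ cells, followed by $\Lambda$ new single markers;
\item $\Lambda^2$ groups, each made of a repeated marker and then $\Lambda$ new single markers, every repeated marker being used in $\Lambda$ groups;
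\item the $\Lambda$ repeated markers, once each.
\end{itemize}
The second cell of the left half is the \emph{test cell} $[c\,c]$. The other cells are $[f]$.
\end{itemize}
Let $N\geq2\Lambda^3$ be the number of holes of $\varphi(u)$. We discard the letters that occur in no $\varphi^n(u)$.

\begin{lemma}\label{lem:gap}
Fix an occurrence of a marker $m$ in $\varphi(u)$. Give each $u$ the value $1$ and each other occurrence of $m$ the value $-2$. Then the sum of the values on the side containing the middle of $\varphi(u)$ exceeds the sum on the other side by more than $2\Lambda$.
\end{lemma}

\begin{proof}
In the $j$-th hole from the middle, the letters $u$ contribute $2j-1$ to the difference. If $m$ is not repeated, then $j>\Lambda$. If $m$ is repeated and lies in a group, then $j>2\Lambda$ and the other occurrences contribute at least $-2\Lambda$. If $j\leq\Lambda$, they contribute $+2\Lambda$.
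\end{proof}

For the lowest level we use simpler words $\varphi_0(b)$, written with new \emph{initial markers}. The word $\varphi_0(d)$ has $K$ holes, which are distinct single markers. The word $\varphi_0(u)$ is obtained from $\varphi(u)$ by replacing each cell with a single marker and renaming all markers injectively. Lemma~\ref{lem:gap} holds for $\varphi_0(u)$ as well.

Let $\A$ be the set of all markers. We identify them with distinct positive integers in such a way that
\begin{equation}\label{eq:generic}
\text{no sum of one to four terms }\pm\frac1{m-m'}\text{ with distinct pairs }\{m,m'\}\subset\A\text{ vanishes.}
\end{equation}
These sums are finitely many nonzero rational functions, so suitable integers can be found by search.

\subsection{The subshift}

Let $b^{(1)}\in\A^*$ be $\varphi_0(b)$ with the letters $u$ erased. Let $b^{(n+1)}$ be obtained from $\varphi(b)$ by replacing each block letter $b'$ with $b'^{(n)}$. We call $b^{(n)}$ an \emph{$n$-block}. The words $u^{(n)}$ converge to an infinite word $\bx$. It is uniformly recurrent, because every $(n+1)$-block contains $u^{(n)}$. It is aperiodic, because every $u^{(n)}$ has several right extensions. Let $X$ be its subshift. Any three consecutive letters of $\bx$ are distinct, so $\bx$ has no palindrome of length greater than one.

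Each $\omega\in X$ is a concatenation of $n$-blocks separated by single markers, whose positions we call \emph{$n$-sites}. These nested decompositions can be read off locally: the $1$-blocks are the maximal runs of initial markers, and $\varphi(b)$ is recognized by its first three letters. Every integer is a $0$-site, and the only $0$-block is the empty word $u^{(0)}$.

The \emph{type} of an $n$-site is the triple $(b,m,b')$ formed by its marker and the letters of the adjacent $n$-blocks. An $(n+1)$-site, seen as an $n$-site, always has type $(u,m,u)$. For $n\geq1$, a marker of a cell has exactly one other type, which occurs at exactly one place in the words $\varphi(b)$. A single marker has no other type.

\begin{lemma}\label{lem:primitive}
One can compute a primitive morphism $\sigma$ over $\A$ with a fixed point and with $X_\sigma=X$.
\end{lemma}

\begin{proof}
Let $U=u^{(j)}$ contain all letters, and put $\sigma(m)=mU$ for each marker $m$ that is not initial. For large $k$ we choose the images of the initial markers so that each contains $U$ and $U\sigma(b^{(1)})=b^{(k)}$ for all $b$.

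For $b\neq u$, cut $U^{-1}b^{(k)}$ into $K$ long pieces. For $b=u$, fix a factor $w$ of $\bx$ and cut it into $2\Lambda$ long pieces. These are the images of the repeated markers, in the order in which they stand in the middle of $u^{(1)}$. By uniform recurrence, $U^{-1}u^{(k)}$ contains $w$ and the pieces required by the groups, in the right order and with long gaps. Cut the gaps into images of the remaining markers. All these choices can be found by search.

Now $U\sigma(b^{(1)}m)=b^{(k)}mU$, and hence $U\sigma(\bx)=\bx$. So $\sigma$ maps factors of $\bx$ to factors of $\bx$. It is primitive, and $X_\sigma=X$ by minimality. Some power of $\sigma$ has a fixed point.
\end{proof}

\section{Properties of solutions}\label{sec:sol}

Fix $\omega\in X$, an energy $E$ and a nonzero solution $\psi$ of \eqref{eq:main}. Let $\pi(x)$ be either $1$ or $(1+|x-x_0|)^{-2}$, and assume that $\Psi=\pi|\psi|$ tends to $0$ at infinity. Let $M_n$ be the maximum of $\Psi$ over the $n$-sites, and choose $s_0$ with $\Psi(s_0)=M_0$.

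In this section, implied constants depend only on the objects of Section~\ref{sec:morph}, and $o(1)$ tends to $0$ as $\lambda\to\infty$. Both are uniform in $n$, $\omega$, $E$, $\psi$ and $x_0$. The letter $\gamma$ denotes small positive constants. All estimates are effective, so the threshold $\lambda_0$ above which they hold is computable.

Let $\theta_n\leq e^{O(n+1)}$ bound the ratio of two values of $\pi$ on an $(n+1)$-block together with its two end sites. Let $C_0$ be a constant, large enough for \eqref{eq:C0} below. Write $W_n(b)=W(b^{(n)})$, with $W_n(o_0)=0$, and
\[
T_n=W_n(u),\qquad T_0=\log\lambda,\qquad T_{-1}=T_0/\Lambda .
\]
Let $a_n(b,m,b')$ be the coefficient \eqref{eq:three} of an $n$-site of type $(b,m,b')$.

\subsection{The description of a level}

We attach to each level $n$ a site $s_n$ with marker $m_n$, at most one \emph{active} block letter, a \emph{background marker} $m_n^\circ$, and a number $\eta_n=e^{-h_n}$. Level $0$ has no active letter, and $m_0^\circ=m_0$, $h_0=3T_{-1}$. A level is \emph{critical} if $\M$ halts and its active letter is $c$. The rules are as follows.
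\begin{itemize}
\item If $s_n$ is an $(n+1)$-site, then level $n+1$ has no active letter and $s_{n+1}=s_n$.
\item Otherwise the active letter $b$ is that of the $(n+1)$-block containing $s_n$. Write $b^{(n+1)}=LZR$, where the \emph{core} $Z$ is the letter at $s_n$, or the test cell if level $n$ is critical. The \emph{imbalance} is
\[
\Delta_{n+1}=W(L)-W(R).
\]
The \emph{light end} of a copy of $b^{(n+1)}$ is the adjacent $(n+1)$-site on its right if $\Delta_{n+1}>0$, and on its left otherwise. Types of light ends are called \emph{light}. We let $s_{n+1}$ be the light end of the copy containing $s_n$, except that $s_{n+1}=s_n$ if level $n+1$ is critical.
\item If some $d\neq u$ is active at level $n+1$, then $h_{n+1}=h_n+C_0(n+1)$. Otherwise $h_{n+1}=3T_n$.
\item If some $d\neq u$ is active at level $n$, then $m^\circ_{n+1}=m^\circ_n$. Otherwise $m^\circ_{n+1}=m_n$.
\end{itemize}
By induction, the active letter is that of the $n$-block containing $s_0$. If $s_0$ lies in an $n$-block and level $n$ is not critical, then $s_n$ is an end of this block.

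\begin{proposition}\label{prop:levels}
Let $\lambda\geq\lambda_0$. The words $L$ and $R$ always have data, and every noncritical level $n$ has the following properties.
\begin{enumerate}[\rm(H1)]
\item $T_n\geq\Lambda T_{n-1}$ and $h_n\leq3T_{n-1}$. Every $n$-block has data, with $l,r=O(n+1)$ and weight at least $10h_n$. Moreover $W_n(d)\leq2KT_{n-1}$ for $d\neq u$.
\item Exactly one type, called \emph{resonant}, has $|a_n|<\eta_n$. It is light if there is an active letter. We have $a_n(b,m,b')=m-m_n+o(1)$ for light types, and $a_n(b,m,b')=m-m^\circ_n+o(1)$ for the others.
\item The site $s_n$ is resonant, and $\Psi(s_n)\geq\eta_nM_n$.
\end{enumerate}
At a critical level, {\rm(H1)} holds for the blocks other than $c^{(n)}$, the types without $c$ satisfy $|a_n|\geq\eta_n$ and $a_n=m-m_n^\circ+o(1)$, and $\Psi(s_n)\geq\eta_nM_n$.

If $\M$ does not halt, then the type of $s_n$ and the difference $s_n-s_0$ depend only on $n$ and $E$.
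\end{proposition}

At level $0$, equation \eqref{eq:main} at $s_0$ gives $|m_0-E|\leq8\mu$, and all claims follow. In the rest of this section we assume the proposition up to level $n$ and prove it at level $n+1$. We put $T=T_n$ and $t=e^{-T}$.

For large $\lambda$ we have $C_0(n+1)\leq T_{n-1}$. Hence $h_n+C_0(n+1)\leq h_{n+1}\leq3T$, and $h_{n+1}\leq4T_{n-1}$ if some $d\neq u$ is active at level $n+1$. In particular $\sum\eta_n=o(1)$. The error terms in (H2) will change by $O(\eta_n)$ in the inductive step, so they remain uniformly small.

\subsection{Elimination of the $n$-sites}

Let $v$ be a factor of some $b^{(n+1)}$ made of consecutive $n$-blocks. Suppose that it contains no resonant site, and no block $c^{(n)}$ if level $n$ is critical. Then Lemma~\ref{lem:chain} applies with $\eta=\eta_n$. By (H2), $\log|a_n|=O(1)$ except possibly at the markers $m_n$ and $m_n^\circ$, where it lies between $-h_n$ and $O(1)$. Therefore
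\begin{equation}\label{eq:sum}
\Bigl|W(v)-\sum_{b'^{(n)}\text{ in }v}W_n(b')\Bigr|\leq
\begin{cases}2h_n+O(1)&\text{if }b\neq u,\\ 2(\Lambda+1)h_n+O(1)\leq7T&\text{if }b=u.\end{cases}
\end{equation}
The same bounds hold for the total error of several disjoint factors of one block. By (H1), the blocks other than $u^{(n)}$ contribute at most $T/20$ to the sum.

We will need one more consequence of Lemma~\ref{lem:chain}. The first $n$-sites inside $u^{(n+1)}$ and $d^{(n+1)}$ have types that differ only in the marker. By (H2), their coefficients are $O(1)$ and differ by at least $1/2$, so their reciprocals differ by at least $\gamma$. Thus:
\begin{itemize}
\item[$(*)$] Let $v$ and $v'$ be prefixes of $u^{(n+1)}$ and $d^{(n+1)}$ as above, each with at least two blocks. Then their values of $l$ differ by at least $\gamma t^2$. The same holds for suffixes and $r$.
\end{itemize}

Let $\bar a(b,m,b')$ be the coefficient at level $n+1$ computed with $l_L$ and $r_R$ in place of the values $l$ and $r$ of the active block.

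\begin{lemma}\label{lem:elim}
The inactive $(n+1)$-blocks and the words $L$, $R$ have data, and
\begin{equation}\label{eq:abar}
\bar a(b,m,b')=a_n(u,m,u)+O(t^2/\eta_n).
\end{equation}
Moreover:
\begin{enumerate}[\rm(i)]
\item If $d$ is inactive, then $KT\leq W_{n+1}(d)\leq2KT$. If $u$ is inactive, then $T_{n+1}\geq NT/2$.
\item If $u$ is active, then $|\Delta_{n+1}|\geq\frac32\Lambda T$.
\item If no letter is active, then {\rm(H2)} and {\rm(H3)} hold at level $n+1$.
\item If a letter is active, then $|\bar a|\geq4\eta_{n+1}$ for all types, and the values of $\bar a$ at two distinct light types differ by at least $4\eta_{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case A: level $n$ is critical, or the resonant type occurs at one place only in the $(n+1)$-blocks and never at an $(n+1)$-site.} This place, or the test cell, is the core. Lemma~\ref{lem:chain} applies directly to $L$, $R$ and the inactive blocks. It gives \eqref{eq:abar}, and \eqref{eq:sum} and Lemma~\ref{lem:gap} give (i) and (ii). The types $(u,m,u)$ of $(n+1)$-sites are not resonant, so
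\begin{equation}\label{eq:caseA}
|\bar a|\geq\eta_n/2 .
\end{equation}

\emph{Case B: otherwise.} The resonant type is $(u,m,u)$, where $m=m_n$ is not initial or is a repeated initial marker. Cut $\omega$ at all $(n+1)$-sites and all resonant $n$-sites. Each resulting \emph{segment} contains more than $K$ blocks $u^{(n)}$, so its weight is at least $100T$ by \eqref{eq:sum}. The coefficient of a resonant site $x$ with respect to the two adjacent segments is
\[
\tilde a(x)=a_n(u,m,u)-t^2\bigl(a_-^{-1}+a_+^{-1}+o(1)\bigr),
\]
where $a_\pm$ are the coefficients of the two neighbouring $n$-sites. We call the pair of their markers the \emph{window} of $x$. The window determines the position of $x$ inside $u^{(n+1)}$, or its type at level $n+1$ if it is an $(n+1)$-site.

We claim that $|\tilde a(x)-\tilde a(x')|\geq\gamma t^2$ when the windows differ. If $m$ is the first or last marker of a cell, the two windows agree on one side and the claim is $(*)$. In all other cases the windows consist of four distinct markers, none equal to $m$. By (H2), the coefficient at such a marker $m'$ is $m'-m+o(1)$ or $m'-m_n^\circ+o(1)$. At most one of the four coefficients is $o(1)$, and then its reciprocal dominates. If none is, the claim follows from \eqref{eq:generic}.

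If both sites lie inside $u^{(n+1)}$, then $m$ is repeated and all four neighbours have types $(u,m',u)$, with coefficients $m'-m+o(1)$. In that case the difference is also $O(t^2)$.

Equation \eqref{eq:three} for the segments and (H3) give $|\tilde a(s_n)|\leq2\theta_ne^{-100T}/\eta_n\leq e^{-90T}$. Hence every other window has $|\tilde a|\geq\gamma t^2$. We now apply Lemma~\ref{lem:chain} to the segments, with $\eta=e^{-3T}$. It shows that $L$, $R$ and the inactive blocks have data. Their values of $l$ and $r$ are those of their outer segments up to $O(e^{-190T})$, which proves \eqref{eq:abar}. Each resonant site inside one of these words adds at least $-2T-O(1)$ to its weight, and exactly $-2T+O(1)$ in $L$ and $R$. So (i) and (ii) follow from \eqref{eq:sum} and Lemma~\ref{lem:gap}.

If $s_n$ is an $(n+1)$-site, its type is the only one with $|\bar a|<\eta_{n+1}=e^{-3T}$. As $M_{n+1}\leq M_n$, this gives (iii). Otherwise $u$ is active, and $|\bar a|\geq\gamma t^2\geq4\eta_{n+1}$ for all types.

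It remains to compare two light types, in both cases. If their markers differ, use \eqref{eq:abar}. If their markers agree, then $u$ is active, and the types are $(u,m,u)$ and $(u,m,d)$, or their mirror images. By $(*)$, the values differ by at least $\gamma t^2\geq4e^{-3T}$.
\end{proof}

The proof also shows that, when level $n$ is not critical, $E$ determines the position of $s_n$ in the decomposition of level $n+1$. In Case A it is the unique place of the resonant type, and in Case B it is given by the unique window with $|\tilde a|\leq e^{-90T}$. This gives the last claim of Proposition~\ref{prop:levels}.

\subsection{The imbalance follows the recurrence}

\begin{lemma}\label{lem:imbalance}
If level $n+1$ has an active letter and is not critical, then $|\Delta_{n+1}|\geq20h_{n+1}$.
\end{lemma}

\begin{proof}
For the letter $u$ this is Lemma~\ref{lem:elim}(ii). Suppose that $d$ is active. Call a level $j\geq1$ \emph{central} if $s_j$ is an end of the $j$-block in the central cell of a $(j+1)$-block. If level $n$ is not central, then $L$ and $R$ contain different numbers of blocks $u^{(n)}$, and \eqref{eq:sum} gives
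\begin{equation}\label{eq:off}
|\Delta_{n+1}|\geq T/2\geq20h_{n+1}.
\end{equation}

Otherwise, let $n_0,\dots,n=n_0+k$ be the longest sequence of consecutive central levels ending at $n$. If the central cell at level $n_0$ is $[p_i]$, then at level $n_0+\ell$ it is $[p_{i+\ell}]$, and $p_{i+\ell}$ is active there for $\ell\geq1$. Put
\[
S=W_{n_0}(p_i),\qquad y_\ell=\pm W_{n_0+\ell}(p_{i+\ell})/S\qquad(0\leq\ell\leq k),
\]
with the sign $+$ when $s_{n_0+\ell}$ is the right end of the block. Thus $y_0=\pm1$. Formula \eqref{eq:active} below, already established at the levels up to $n$, gives
\begin{equation}\label{eq:ydelta}
|Sy_\ell-\Delta_{n_0+\ell}|\leq h_{n_0+\ell}\qquad(1\leq\ell\leq k).
\end{equation}

At level $n_0$ there are two possibilities. Either $p_i$ is inactive, and $S\geq KT_{n_0-1}$. Or it is active, and then $S\geq T_{n_0-1}/3$ by \eqref{eq:off} and \eqref{eq:active}, while $h_{n_0}\leq4T_{n_0-2}$. In both cases $h_{n_0}\leq3S/K$ and $KT_{n_0-2}\leq S/K$. Since $h_{n_0}\geq C_0n_0$, we also get
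\begin{equation}\label{eq:h}
h_{n_0+\ell+1}\leq3(\ell+1)^2h_{n_0}\leq9(\ell+1)^2S/K\qquad(0\leq\ell\leq k).
\end{equation}

Let $n'=n_0+\ell$, and suppose that the next active letter is $p_{i+\ell+1}$. The two sides of its central cell contain equally many letters $u$ and equally many letters $f$. So \eqref{eq:sum} gives
\[
\Delta_{n'+1}=Sy_\ell+\sum_j\alpha_{i+\ell,j}\bigl(W_{n'}(q_{i+\ell-j,j})-W_{n'}(o_j)\bigr)
\]
up to an error of $2h_{n'}+O(1)$. The letters $q$ and $o$ are inactive at the levels $n_0,\dots,n$. At each such level $n''$ and for $j\geq1$, we have
\[
W_{n''}(q_{i',j})-W_{n''}(o_j)=W_{n''-1}(q_{i',j-1})-W_{n''-1}(o_{j-1})
\]
up to an error of $4h_{n''-1}+O(1)$, where the right side is read as $0$ if $n''=1$. Iterate this identity. If $j\leq\ell$, we arrive at $S|y_{\ell-j}|$. If $j>\ell$, we arrive at level $n_0-1$, with a number of modulus at most $2KT_{n_0-2}$.

Put $y_{k+1}=\Delta_{n+1}/S$ if the letter active at level $n+1$ is $p_{i+k+1}$. Together with \eqref{eq:ydelta} and \eqref{eq:h}, we have obtained the recurrence \eqref{eq:rec} with
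\[
S|e_\ell|\leq C_1\bigl(h_{n_0+\ell+1}+KT_{n_0-2}\bigr)\leq\delta(\ell+1)^2S .
\]
So $y$ is a trajectory. If instead $c$ is active at level $n+1$, the same computation gives
\begin{equation}\label{eq:output}
\Delta_{n+1}=S(z+e_k),\qquad |e_k|\leq\delta(k+1)^2,
\end{equation}
where $z$ is the output of $y_0,\dots,y_k$. As level $n+1$ is not critical, $\M$ does not halt in this case. In both cases Proposition~\ref{prop:rec} yields $|\Delta_{n+1}|\geq2^kS/40$. This is at least $20h_{n+1}$ by \eqref{eq:h}, since $K\geq10^5$.
\end{proof}

\subsection{The active block}

If level $n+1$ is critical or has no active letter, Lemma~\ref{lem:elim} completes the inductive step. So assume that it is noncritical, with active letter $b$. By symmetry let $\Delta_{n+1}>0$. Put $\eta=\eta_{n+1}$, so that $|t_L/t_R|\leq\eta^{20}$ by Lemma~\ref{lem:imbalance}. We use the notation of Lemma~\ref{lem:core}.

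\medskip\noindent\emph{Step 1: the core.} Consider the vectors $(\psi(x),\mu\psi(x+1))$ at the two ends of a $j$-block, $j\leq n$. If the block has data, they are related by a matrix of determinant $1$ and norm $O((j+1)^2e^{T_j})$. A block $d^{(j)}$ consists of at most $4K$ blocks of level $j-1$, which covers $c^{(j)}$ at a critical level. Hence
\begin{equation}\label{eq:cross}
\text{crossing a $j$-block changes the norm of this vector by a factor of at most }e^{2T_j}.
\end{equation}
If the core is a letter, then $\|A\|\leq\Gamma$ for a constant $\Gamma\geq1$. If it is the test cell, it consists of at most $8K$ blocks of level $n-1$, and we may take $\Gamma=e^T$. In this case we also have $|\psi(s_n)|\leq\Gamma(|\zeta_+|+|t_R\psi_+|)$. For large $C_0$ and $\lambda$, in both cases,
\begin{equation}\label{eq:C0}
100\,\theta_n^2\,\Gamma\leq\eta_n/\eta .
\end{equation}

\noindent\emph{Step 2: the resonant type.} For an $(n+1)$-site $x$, let $F(x)=t_R\zeta_+$ if the block on its left is active, and $F'(x)=t_L\zeta_-$ if the block on its right is active. Otherwise let these numbers be $0$. Call a quantity attached to $x$ \emph{negligible} if $\pi(x)$ times its modulus is $O(\eta^5M_{n+1})$. Here $M_{n+1}>0$, since $\psi$ cannot vanish at both ends of a block with data.

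By \eqref{eq:flux}, the quantity $\bar a\psi(x)-F(x)-F'(x)$ consists of terms coming from inactive blocks, so it is negligible. For each copy of the active block, the first row of \eqref{eq:A} gives
\[
|t_L\zeta_-|\leq\eta^{20}\,\Gamma\,\bigl(|t_R\zeta_+|+|\psi_+|\bigr).
\]
Since $\sup\pi|F|$ is finite, these two facts imply $\sup\pi|F|=O(M_{n+1})$. Hence $F'$ and $\bar a\psi-F$ are negligible. The second row of \eqref{eq:A} reads
\begin{equation}\label{eq:row2}
(A_{21}/t_R^2)\,F+A_{22}\,\psi_+=(t_L/t_R)\,\psi_- .
\end{equation}
The vector $(A_{21}/t_R^2,A_{22})$ has norm at least $1/\Gamma$. If $(v_1,v_2)$ is its normalization, then $v_1F+v_2\psi$ is negligible at every light end.

Let $x^*$ be an $(n+1)$-site with $\Psi(x^*)=M_{n+1}$. As $|\bar a|\geq4\eta$, we have $F(x^*)\neq0$, so $x^*$ is a light end and $v_1\bar a(x^*)+v_2=O(\eta^5)$. Since $\bar a=O(1)$, this forces $|v_1|\geq\gamma$. Thus $A_{21}\neq0$, and the active block has data $(t',l,r)$ with
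\[
\rho:=r-r_R=-v_2/v_1=\bar a(x^*)+O(\eta^5),\qquad \eta\leq|\rho|=O(1).
\]
If the core is a letter, then $|A_{22}|=1$. If it is the test cell, then $t_R^2\leq\eta_n/4\leq|\rho|$ by \eqref{eq:sum} and \eqref{eq:caseA}. So $|A_{21}|\leq|A_{22}|$, and $|A_{22}|\geq1/(2\Gamma)$. Lemma~\ref{lem:core} now gives $l=l_L+O(\eta^{30})$ and
\begin{equation}\label{eq:active}
W_{n+1}(b)=|\Delta_{n+1}|-\log|\rho|+\log|A_{22}| .
\end{equation}
With \eqref{eq:sum} and Lemmas~\ref{lem:elim} and~\ref{lem:imbalance}, this proves (H1). Up to $O(\eta^5)$, the coefficient $a_{n+1}$ equals $\bar a-\bar a(x^*)$ for light types and $\bar a$ for the others. So (H2) follows from \eqref{eq:abar} and Lemma~\ref{lem:elim}(iv), and the resonant type is that of $x^*$.

\medskip\noindent\emph{Step 3: the site $s_{n+1}$.} By \eqref{eq:row2}, every copy of the active block satisfies $t_R\zeta_+=\rho\psi_++t'\psi_-$, where $|t'/\rho|\leq\eta^{18}$. The copy adjacent to $x^*$ and the copy containing $s_n$ give respectively
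\[
M_n\geq\frac{|\rho|}{2\theta_n|t_R|}\,M_{n+1},\qquad
\eta_nM_n\leq\Psi(s_n)\leq\frac{2\theta_n\Gamma|\rho|}{|t_R|}\bigl(\Psi(s_{n+1})+\eta^{18}M_{n+1}\bigr).
\]
By \eqref{eq:C0}, $\Psi(s_{n+1})\geq\eta M_{n+1}$. At a nonresonant $(n+1)$-site, \eqref{eq:three} gives $\Psi\leq2\theta_n\eta^9M_{n+1}<\eta M_{n+1}$. So $s_{n+1}$ is resonant. This proves (H3) and completes the proof of Proposition~\ref{prop:levels}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\sigma$ be the morphism of Lemma~\ref{lem:primitive}, and let $\lambda\geq\lambda_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\omega\in X$, and let $\psi(x)=O(1+|x|)$ be a nonzero solution of \eqref{eq:main}. For any $x_0$ we can apply Proposition~\ref{prop:levels} with $\pi(x)=(1+|x-x_0|)^{-2}$. Let $s_0$ and $s'_0$ be maximum points of $\Psi$ for two choices of $x_0$. By the last claim of the proposition, $\omega$ agrees with its shift by $s'_0-s_0$ on the two $n$-blocks adjacent to $s_n$, for every $n$. As $X$ has no periodic point, $s'_0=s_0$.

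Thus a single site $s$ maximizes $\Psi$ for every $x_0$. The inequality $\Psi(x_0)\leq\Psi(s)$ reads
\[
|\psi(x_0)|\leq|\psi(s)|\,(1+|x_0-s|)^{-2}.
\]
So $\psi\in\ell^2(\Z)$. By Theorem~\ref{thm:known}(ii), the spectral measures are carried by eigenvalues.
\end{proof}

From now on $\M$ halts, and $k$ is given by Proposition~\ref{prop:rec}(c). We say that a site is \emph{well placed at level} $n_0\geq3$ if the blocks containing it are nested as follows:
\begin{itemize}
\item its $(n_0-2)$-block is the second $u$ of a block $f$;
\item this block $f$ lies in the last cell of an $n_0$-block $p_0$;
\item for $0\leq\ell<k$, its $(n_0+\ell)$-block $p_\ell$ lies in the central cell of a block $p_{\ell+1}$;
\item its $(n_0+k)$-block $p_0$ lies in the central cell of a block $c$.
\end{itemize}

\begin{proposition}\label{prop:noeig}
If the origin of $\omega$ is well placed at infinitely many levels, then $H_\omega$ has no eigenvalue.
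\end{proposition}

\begin{proof}
Let $\psi\in\ell^2(\Z)$ be a nonzero solution. Apply Section~\ref{sec:sol} with $\pi=1$, and normalize $|\psi(s_0)|=\max|\psi|=1$. The blocks containing the origin exhaust $\Z$, so $s_0$ is also well placed at infinitely many levels $n_0$. Put $n=n_0+k$. In this proof, implied constants may depend on $k$ but not on $n_0$.

\emph{The block $c$ is balanced.} The site $s_{n_0-2}$ is an end of the block $u$ containing $s_0$. So the background marker at the levels $n_0-1,\dots,n+1$ is a marker of $\varphi(f)$. The levels $n_0,\dots,n$ are central and level $n_0-1$ is not. The trajectory in the proof of Lemma~\ref{lem:imbalance} has initial phase $0$ and $y_0=1$, and \eqref{eq:output} holds.

The background marker does not occur in the images of the letters $p$, $q$, $o$ and $c$. By (H2), at the levels $n_0,\dots,n$ all nonresonant coefficients inside these images have modulus at least $1/2$. So the errors in \eqref{eq:sum} for these words are $O(1)$. By \eqref{eq:abar} we also have $|\rho|\geq1/2$ in \eqref{eq:active}, so the errors in \eqref{eq:ydelta} are $O(1)$. For $\ell\geq J$, no term refers to a level below $n_0$. Therefore $Se_\ell=O(1)$ for $J\leq\ell\leq k$. Proposition~\ref{prop:rec}(c) and \eqref{eq:output} give
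\[
\Delta_{n+1}=O(1).
\]

\emph{The two copies of $c$ resonate.} Write $c^{(n+1)}=LZR$ as before. Then $|t_L|\asymp|t_R|\geq e^{-2KT_n}$. Consider the test cell containing $s_0$. Let $\psi_1,\psi_2,\psi_3$ be the values of $\psi$ at its three markers, and $\zeta_1,\zeta_2$ the values at the cores of its two blocks. One of these cores is $s_n$, so $\zeta=\max(|\zeta_1|,|\zeta_2|)\geq\eta_nM_n$. The equations \eqref{eq:three} at these five sites are
\begin{gather*}
\bar a_1\psi_1=t_L\zeta_1+O(e^{-T_{n+1}}M_n),\qquad
\bar a_2\psi_2=t_R\zeta_1+t_L\zeta_2,\qquad
\bar a_3\psi_3=t_R\zeta_2+O(e^{-T_{n+1}}M_n),\\
a\,\zeta_1=t_L\psi_1+t_R\psi_2,\qquad a\,\zeta_2=t_L\psi_2+t_R\psi_3 .
\end{gather*}
The coefficient $a$ is the same for both cores, and $|\bar a_i|\asymp1$ by \eqref{eq:abar}. Eliminate $a$ from the last two equations and substitute the first three. We obtain
\[
\zeta_2^2-\zeta_1^2=O(|\zeta_1\zeta_2|)+O\bigl(e^{-T_{n+1}+2KT_n+h_n}\bigr)\,\zeta^2 .
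\]
The exponential factor tends to $0$ as $n_0\to\infty$. Hence $|\zeta_1|\asymp|\zeta_2|$.

\emph{The peak is duplicated.} Let $s_n+D$ be the other core, so that $|D|=|c^{(n+1)}|+1$. Put
\[
\kappa=\psi(s_n+D)/\psi(s_n),\qquad \phi(x)=\psi(x+D)-\kappa\,\psi(x).
\]
Then $|\kappa|\asymp1$. The function $\phi$ is bounded, vanishes at $s_n$, and solves \eqref{eq:main} on the block $c^{(n+1)}$ containing $s_n$. One of the $n$-blocks adjacent to $s_n$ is $u^{(n)}$. Its data and the equation at $s_n$ give $\mu\,\phi(s_n\pm1)=O(e^{-T_n})$.

The other adjacent block is $p_0^{(n)}$, and it contains $s_0$. To go from $s_n$ to $s_0$ we cross at most $4K$ blocks of level $n-1$, and at most $2N$ blocks of each lower level. By \eqref{eq:cross}, the logarithm of the total factor is at most $8KT_{n-1}+8NT_{n-2}$. Since $u$ is inactive at level $n$, Lemma~\ref{lem:elim}(i) gives $T_n\geq NT_{n-1}/2$, so this is at most $T_n/2$. Therefore $\phi(s_0)=O(e^{-T_n/2})$.

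It follows that $|\psi(s_0+D)|\asymp1$ for arbitrarily large $|D|$. This contradicts $\psi\in\ell^2(\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Every $(n_0+k+3)$-block contains a block $u^{(n_0-2)}$ all of whose sites are well placed at level $n_0$. By induction, $u^{(j)}$ is the longest $j$-block and $|u^{(j+1)}|+1\leq2N(|u^{(j)}|+1)$. So the probability that the origin is well placed at level $n_0$ is bounded below, independently of $n_0$. With positive probability this happens at infinitely many levels.

By Proposition~\ref{prop:noeig}, the set of $\omega$ without eigenvalues has positive measure. It is shift invariant, so it has full measure by ergodicity and is dense by minimality. Theorem~\ref{thm:known}(i) completes the proof.
\end{proof}

Corollary~\ref{cor:main} follows by taking $\lambda=\lambda_0$, since each property in it holds in exactly one of the two cases of Theorem~\ref{thm:main}.

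\section{Comments and open questions}\label{sec:open}

\begin{itemize}
\item The machines that do not halt cannot be enumerated. Hence no effective list of sufficient conditions, even an infinite one, covers all the localized cases. Applying Theorem~\ref{thm:main} to a machine which searches for a contradiction in ZFC gives a specific morphism and coupling. If ZFC is consistent, all the corresponding operators have pure point spectrum, and ZFC does not prove it.

\item Our alphabets are large. Is the spectral type decidable for binary morphisms, where the palindromic case is described by Tan's theorem \cite{Tan}? The same question can be asked for marked morphisms and for morphisms of constant length.

\item The proof needs large coupling. Do the conclusions of Theorem~\ref{thm:main} on the spectral type hold for every $\lambda>0$?

\item Part (ii) allows an exceptional set of $\omega$. We do not know whether the existence of an eigenvalue for at least one $\omega\in X_\sigma$ is decidable.

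\item The theorem concerns the spectral problem for which class~$\cP$ was introduced. It says nothing on the combinatorial question of which palindromic languages are generated by class~$\cP$.
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{BCLP} J. Bausch, T. Cubitt, A. Lucia and D. P\'erez-Garc\'ia, Undecidability of the spectral gap in one dimension, \emph{Phys. Rev. X} 10 (2020), 031038.

\bibitem{Col} M. J. Colbrook, Computing spectral measures and spectral types, \emph{Comm. Math. Phys.} 384 (2021), 433--501.

\bibitem{CC} M. J. Colbrook and G. Coote, Sharp computational bounds for spectral types of Schr\"odinger operators, arXiv:2609.08945 (2026).

\bibitem{CPW} T. Cubitt, D. P\'erez-Garc\'ia and M. Wolf, Undecidability of the spectral gap, \emph{Nature} 528 (2015), 207--211.

\bibitem{Dam00} D. Damanik, Singular continuous spectrum for a class of substitution Hamiltonians II, \emph{Lett. Math. Phys.} 54 (2000), 25--31.

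\bibitem{DamGordon} D. Damanik, Gordon-type arguments in the spectral theory of one-dimensional quasicrystals, in \emph{Directions in Mathematical Quasicrystals}, Amer. Math. Soc., 2000, 277--305; arXiv:math-ph/9912005.

\bibitem{DamSurvey} D. Damanik, Schr\"odinger operators with dynamically defined potentials, \emph{Ergodic Theory Dynam. Systems} 37 (2017), 1681--1764.

\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators I. General Theory}, Amer. Math. Soc., 2022.

\bibitem{DKL} D. Damanik, R. Killip and D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, \emph{Comm. Math. Phys.} 212 (2000), 191--204.

\bibitem{DJR} M. Dulea, M. Johansson and R. Riklund, Localization of electrons and electromagnetic waves in a deterministic aperiodic system, \emph{Phys. Rev. B} 45 (1992), 105--114.

\bibitem{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983), 151--184.

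\bibitem{HVZ} T. Harju, J. Vesti and L. Q. Zamboni, On a question of Hof, Knill and Simon on palindromic substitutive systems, \emph{Monatsh. Math.} 179 (2016), 379--388.

\bibitem{HKS} A. Hof, O. Knill and B. Simon, Singular continuous spectrum for palindromic Schr\"odinger operators, \emph{Comm. Math. Phys.} 174 (1995), 149--159.

\bibitem{KCG} P. Koiran, M. Cosnard and M. Garzon, Computability with low-dimensional dynamical systems, \emph{Theoret. Comput. Sci.} 132 (1994), 113--128.

\bibitem{Labbe} S. Labb\'e, A counterexample to a question of Hof, Knill and Simon, \emph{Electron. J. Combin.} 21 (2014), P3.11.

\bibitem{LP} S. Labb\'e and E. Pelantov\'a, Palindromic sequences generated from marked morphisms, \emph{European J. Combin.} 51 (2016), 200--214.

\bibitem{Minsky} M. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{NN} Q. Niu and F. Nori, Renormalization-group study of one-dimensional quasiperiodic systems, \emph{Phys. Rev. Lett.} 57 (1986), 2057--2060.

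\bibitem{Que} M. Queff\'elec, \emph{Substitution Dynamical Systems -- Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{SS} H. Siegelmann and E. Sontag, On the computational power of neural nets, \emph{J. Comput. System Sci.} 50 (1995), 132--150.

\bibitem{Simon} B. Simon, Operators with singular continuous spectrum: I. General operators, \emph{Ann. of Math.} 141 (1995), 131--145.

\bibitem{Tan} B. Tan, Mirror substitutions and palindromic sequences, \emph{Theoret. Comput. Sci.} 389 (2007), 118--124.

\end{thebibliography}

\end{document}
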